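# The Exact Finite Temperature Effective Potential and the Order of the $\lambda\Phi^4$ Phase Transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exact finite temperature effective potential of the $\lambda\Phi^4$ theory, for a real or a complex field, with a spatial lattice as cut-off. We prove that the phase transition is second order for every positive coupling and every cut-off. The order parameter is continuous, there is no latent heat, and the curvature of the potential vanishes at the transition. The same argument proves that the transition of the XY model is continuous in three or more dimensions.

## 1. Introduction

Spontaneously broken symmetries are restored at high temperature [1], and the cosmological consequences depend on whether the transition is first order. The loop expansion cannot decide this in the $\lambda\Phi^4$ theory. Its expansion parameter is $\lambda T/M$, where $M$ is the effective mass, and this is not small near the transition.

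Amelino-Camelia and Pi [2] summed the daisy and superdaisy diagrams in the Hartree–Fock approximation. At the critical temperature they found degenerate minima at $\phi=0$ and $\phi=\phi_b$. Since $\phi_b$ lies in the region $\phi\lesssim\sqrt\lambda\,T$, where the resummation is unreliable, they could conclude only that the transition is second order or very weakly first order.

It was later shown that this approximation never gives a second order transition [3], whereas two-loop truncations do [4]. Dimensional reduction and lattice simulations also support a second order transition; see [5]. These approaches do not exclude a first order transition for all values of the couplings.

Proofs of continuity exist for one-component spin systems: the Ising model [6], the quantum Ising model [7], and the classical lattice $\phi^4$ model [8]. The last result applies to the real thermal field if imaginary time is discretized, but continuity need not survive the limit of continuous time. All these proofs use random currents or their relatives.

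Less is known for two components. The invariant state of the XY model is known to be unique wherever the free energy is differentiable, hence at almost all temperatures [9]. Continuity of its transition is listed as open in every dimension $d\ge3$ in [10].

We shall settle the question for the real and the complex thermal field, without any expansion. The idea is as follows. Suppose that two phases of different energy coexist. Weaken the couplings slightly, which favours the less ordered phase. At the same time insert a dilute set of sources of strength $s$, which favours the more ordered one. We show that the most ordered state is selected *exactly* on an interval of $s$. The Lee–Yang theorem makes the free energy analytic in $s$, so this selection persists down to $s=0$, which is a contradiction.

To our knowledge this step is new. The passage from energies to other correlation functions follows ideas of Lebowitz [11] and of [9], and the final use of the infrared bound follows [6].

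## 2. $\lambda\Phi^4$ Theory

### 2.1. The Exact Effective Potential

The field $\Phi$ is real ($N=1$) or complex ($N=2$), and we write $\Phi\cdot\Phi'=\mathrm{Re}\,\Phi\bar\Phi'$. As in [2], we cut off spatial momenta, keep all Matsubara frequencies, and take the bare coupling $\lambda$ positive. Our cut-off is a cubic lattice, whose spacing is the unit of length. The Hamiltonian is

$$
H=\sum_x\Big[\tfrac12|\Pi_x|^2+\tfrac12\sum_{i=1}^3|\Phi_{x+e_i}-\Phi_x|^2+\frac{m^2}{2}|\Phi_x|^2+\frac{\lambda}{4!}|\Phi_x|^4-j\,\mathrm{Re}\,\Phi_x\Big].\tag{1}
$$

On a periodic lattice of even side $L$, the free energy and the effective potential are defined by

$$
\mathcal F(j)=-T\lim_{L\to\infty}L^{-3}\ln\mathrm{Tr}\,e^{-H/T},\qquad V_T(\phi)=\sup_j\,[\mathcal F(j)+j\phi].\tag{2}
$$

The exact $V_T$ is convex. It takes its minimum on the interval $|\phi|\le\phi_0$, where $\phi_0=-\mathcal F'(0^+)$ is the order parameter. Its curvature at the origin is

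$$
M_T^2=\limsup_{\phi\to0}\,2\,[V_T(\phi)-V_T(0)]/\phi^2 .\tag{3}
$$

**Theorem.** *Let $N=1$ or $2$. Throughout the region $T>0$, $\lambda>0$, $m^2\in\mathbb R$:*

1. *$\phi_0$ is a continuous function of $(T,m^2,\lambda)$.*
2. *The free energy $V_T(0)$ is continuously differentiable in $(T,m^2,\lambda)$. In particular, there is no latent heat.*
3. *At every boundary point of the broken phase $\{\phi_0>0\}$, the only minimum of $V_T$ is $\phi=0$. The curvature $M_T^2$ vanishes at that point, and tends to zero as the point is approached.*

For the proof we put $\beta=1/T$ and $\Phi(\beta\tau)=\sqrt\beta\,\psi(\tau)$, so that $\tau$ has period one. Let $d\eta$ be the Gaussian measure on periodic paths with covariance $(1-\partial_\tau^2)^{-1}$ for each real component. The path integral has weight $e^{E}\prod_xd\eta(\psi_x)$, where

$$
E=\int_0^1\!d\tau\Big[\sum_{\langle xy\rangle}J\,\psi_x\cdot\psi_y+\sum_x\big(a|\psi_x|^2-g|\psi_x|^4+h\,\mathrm{Re}\,\psi_x\big)\Big],\tag{4}
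$$

$$
J=\beta^2,\qquad 2a=1-\beta^2(m^2+6),\qquad g=\beta^3\lambda/4!,\qquad h=\beta^{3/2}j .\tag{5}
$$

Let $p$ be the logarithm of this integral per site, in the infinite volume limit. Then $-\beta\mathcal F=p-N\ln(2\sinh\frac12)$. Hence $\phi_0=\sqrt\beta\,\sigma_0$, with $\sigma_0=\partial_hp|_{h=0^+}$.

### 2.2. Correlation Inequalities and Infinite Volume States

We allow the couplings $\gamma=(J,a,g,h)$ to depend on position, and $J,a$ to depend also on $\tau$. We always require $J,h\ge0$ and $g>0$. We write $\gamma\ge\gamma'$ if $J\ge J'$, $a\ge a'$, $g\le g'$ and $h\ge h'$.

Let $\mathcal K$ be the set of sums and integrals, with non-negative coefficients, of real parts of monomials in the $\psi_x(\tau)$ and $\bar\psi_x(\tau)$. It is closed under multiplication. We use four known results, all valid for $N=1,2$.

**Ginibre's inequality** [12]. Take independent fields $\psi,\psi'$ with couplings $\gamma\ge\gamma'$, and write $F'=F(\psi')$. For $F_i\in\mathcal K$ and any choice of signs,

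$$
\Big\langle\prod_i(F_i\pm F_i')\Big\rangle_{\gamma\otimes\gamma'}\ge0 .\tag{6}
$$

In particular, for $F,G\in\mathcal K$,

$$
0\le\langle F\rangle_{\gamma'}\le\langle F\rangle_\gamma,\qquad\langle FG\rangle\ge\langle F\rangle\langle G\rangle .\tag{7}
$$

**The Lee–Yang theorem** [13]. The partition function does not vanish when the $h_x$ are complex with $\mathrm{Re}\,h_x>0$ for all $x$.

**The infrared bound** [14]. For uniform couplings on the periodic lattice, the unitary Fourier transform of each real component satisfies

$$
\langle|\hat\psi(n,k)|^2\rangle\le\frac1{(2\pi n)^2+J\hat k^2},\qquad\hat k^2=\sum_i(2-2\cos k_i),\quad(n,k)\ne(0,0).\tag{8}
$$

**The Simon–Lieb inequality** [15]. Let $h=0$ and $c_{xy}(\tau)=\langle\mathrm{Re}\,\psi_x(0)\,\mathrm{Re}\,\psi_y(\tau)\rangle$. Let $c^Q$ be the same function in a cube $Q$ with the bonds leaving $Q$ removed. For $x\in Q$ and $y\notin Q$,

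$$
c_{xy}(\tau)\le J\sum_{\langle vw\rangle:\,v\in Q,\,w\notin Q}\int_0^1\!d\tau'\,c^Q_{xv}(\tau')\,c_{wy}(\tau-\tau').\tag{9}
$$

These are theorems about finite classical ferromagnets, and they extend to (4) in the standard way [16]. Under $d\eta$, the values of a path at equally spaced times form a nearest-neighbour ferromagnetic ring. One replaces the $\tau$-integrals by Riemann sums and takes the limit by dominated convergence.

We also need a bound that is uniform in the volume. Let the couplings lie in a bounded range, with $g$ bounded away from zero, and put $\|\psi_x\|^2=\int|\psi_x|^2d\tau$. For every finite set $B$ and every $A>0$, the joint density of the fields in $B$ relative to $\prod d\eta$ obeys

$$
\rho_B\le C\exp\Big(-A\sum_{x\in B}\|\psi_x\|^2\Big),\tag{10}
$$

with $C$ independent of the volume.

The argument for (10) is that of [17]. Condition on the fields outside $B$, which then act as extra sources. The normalization of the conditional density is at least its value without sources, because averaging over $\psi\to-\psi$ turns the source factor into a hyperbolic cosine. In the numerator, apply the Cauchy–Schwarz inequality to the bonds and use $\int|\psi|^4d\tau\ge\|\psi\|^4$. The conditional density is therefore at most

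$$
C\exp\Big(\sum_{y\in\partial B}\|\psi_y\|^2-A\sum_{x\in B}\|\psi_x\|^2\Big),
$$

where $\partial B$ is the set of outer neighbours of $B$. Take $B=\{x\}$ and $A>6$. Hölder's inequality gives $w\le Cw^{6/A}$ for $w=\max_x\langle e^{A\|\psi_x\|^2}\rangle$, so $w$ is uniformly bounded. Averaging the conditional bound now gives (10).

By (10), every sequence of such states has a subsequence along which all the $\rho_B$ converge weakly. The limit again obeys (10). Expectations of local polynomials converge, even after multiplication by factors of size $\exp(A\sum_B\|\psi_x\|^2)$. Hence the inequalities above and the Schwinger–Dyson equations hold in the limit.

In a limit state we may change finitely many couplings by reweighting, provided $g$ is not lowered. Such a state is determined by its values on $\mathcal K$. Indeed, (10) ensures that the moments determine it, and the imaginary parts of monomials have zero mean by the symmetry $\psi\to\bar\psi$.

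Now fix uniform couplings $\gamma_0=(J,a,g,0)$ with $J>0$. We define two states.

The *free state* $\mu_f$ is the limit of the states $\langle\cdot\rangle_Q$ in growing cubes with the outgoing bonds removed. It exists by (7).

To define the *most ordered state*, put $\gamma_*=(J+1,a+1,g/2,50)$. Fix a sequence $\mathcal L$ of even sides along which the periodic states with couplings $\gamma_*$ converge. Let $\gamma_{x,R}$ equal $\gamma_0$ on the sites and bonds within lattice distance $R$ of $x$, and $\gamma_*$ elsewhere. By reweighting, the corresponding periodic states converge along $\mathcal L$ to a state $\mu_{x,R}$. These states decrease with $R$ on $\mathcal K$, and we set

$$
\mu_+=\lim_{R\to\infty}\mu_{x,R}.
$$

The limit does not depend on $x$, since $\gamma_{x,R+|x-y|}\le\gamma_{y,R}$.

Both $\mu_f$ and $\mu_+$ are invariant under translations in space and in $\tau$, and $\mu_f\le\mu_+$ on $\mathcal K$.

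### 2.3. Dilute Sources

Introduce two elements of $\mathcal K$,

$$
U_x=\int d\tau\Big(|\psi_x|^2+\sum_{i=1}^3\psi_x\cdot\psi_{x+e_i}\Big),\qquad X_x=\sum_{|y-x|\le2}\int d\tau\,\mathrm{Re}\,\psi_y .\tag{11}
$$

The sum in $X_x$ contains 25 sites. We write $U=U_0$ and $X=X_0$. In this subsection we prove

$$
\mu_+(U)=\mu_f(U).\tag{12}
$$

**A local estimate.** Let $\mu=\mu_{0,R}$ with $R\ge2$. Let $\nu$ be a state with $\tau$-independent couplings lying between $(0,a-1,g,0)$ and $\gamma_{0,R}$. Assume that, within distance 2 of the origin, its couplings differ from $\gamma_0$ only in that $J$ and $a$ are lowered by at most $\epsilon\le\min(J,1)$. By (7),

$$
d_y(\tau)\equiv\mu\big(\psi_y(\tau)\cdot\psi_0(0)\big)-\nu\big(\psi_y(\tau)\cdot\psi_0(0)\big)\ge0 .
$$

Let $K(\tau)=\cosh(\tau-\frac12)/(2\sinh\frac12)$ be the kernel of $(1-\partial_\tau^2)^{-1}$. It satisfies $0<K<2$. For $|y|\le1$, Gaussian integration by parts gives the Schwinger–Dyson equation

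$$
\mu\big(\psi_y(0)\cdot\psi_0(0)\big)=N\delta_{y0}K(0)+\int d\tau\,K(\tau)\,\mu\Big(\psi_0(0)\cdot\Big[J\sum_{w\sim y}\psi_w+2a\psi_y-4g|\psi_y|^2\psi_y\Big](\tau)\Big).\tag{13}
$$

Subtract the corresponding equation for $\nu$. The contact terms cancel. The quartic terms contribute a non-positive amount, by (7). The difference in the couplings contributes at most $C\epsilon$, by (10). Hence

$$
d_y(0)\le C\sum_{|w|\le2}\int d_w(\tau)\,d\tau+C\epsilon\qquad(|y|\le1).
$$

Next we use the identity $\mathrm{Re}\,\psi\,\mathrm{Re}\,\psi'=\frac12\psi\cdot\psi'+\frac12\mathrm{Re}(\psi\psi')$. It shows that

$$
X^2-\tfrac12\sum_{|w|\le2}\iint d\tau\,d\tau'\,\psi_w(\tau)\cdot\psi_0(\tau')\in\mathcal K .
$$

By (7), therefore, $\sum_{|w|\le2}\int d_w\,d\tau\le2[\mu(X^2)-\nu(X^2)]$. Since $\mu(U)-\nu(U)=d_0(0)+\sum_id_{e_i}(0)$, we obtain

$$
\mu(U)-\nu(U)\le C_1\big[\mu(X^2)-\nu(X^2)\big]+C_1\epsilon .\tag{14}
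$$

Every power of $X$ lies in $\mathcal K$. Hence, for $1\le s\le2$,

$$
\ln\frac{\mu(e^{sX})}{\nu(e^{sX})}\ge\frac{\mu(e^{sX})-\nu(e^{sX})}{\mu(e^{sX})}\ge\frac{\mu(X^2)-\nu(X^2)}{2C_2},
$$

where $C_2$ is a bound on $\mu(e^{2X})$. The constants $C_1$ and $C_2$ depend only on $\gamma_0$. With $\kappa=1/(2C_1C_2)$ we conclude that

$$
\ln\nu(e^{sX})-\kappa\,\nu(U)\le\ln\mu(e^{sX})-\kappa\,\mu(U)+\kappa C_1\epsilon\qquad(1\le s\le2).\tag{15}
$$

**The free energy of the sources.** Let $Q$ be a cube, and let $t\in(0,1)$ satisfy $\kappa t\le\min(J,1)$. For $x\in Q$, let $\omega_x$ be independent random variables, equal to 1 with probability $t$ and to 0 otherwise. Their average is denoted by $\mathbb E$. Define

$$
Z_\omega(s,t)=\mu_+\Big(\exp\sum_{x\in Q}\big(s\,\omega_xX_x-\kappa t\,U_x\big)\Big),\qquad\Gamma(s)=\frac{\mathbb E\ln Z_\omega(s,t)}{t|Q|}.\tag{16}
$$

Let $\nu_\omega$ be the state obtained from $\mu_+$ by reweighting with this exponential. Its couplings $J$ and $a$ are lowered by at most $\kappa t$. For $0\le s\le2$, the added source on any site is at most 50.

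Differentiating both the weight and the distribution of $\omega$ gives

$$
\partial_t\,\mathbb E\ln Z_\omega=\sum_{x\in Q}\mathbb E\big[\ln\nu_{\omega^x}(e^{sX_x})-\kappa\,\nu_\omega(U_x)\big],\tag{17}
$$

where $\omega^x$ is $\omega$ with $\omega_x$ set to zero.

Fix $R\ge2$. Except with probability $O(R^3t)$, all the $\omega_y$ within distance $R+2$ of $x$ vanish. In that case $\omega^x=\omega$, the couplings of $\nu_\omega$ are at most $\gamma_{x,R}$, and (15) applies with $\epsilon=\kappa t$. In the remaining cases the bracket in (17) is bounded, by (10). Integrating from $t=0$, where $Z_\omega=1$, we find

$$
\Gamma(s)\le\ln\mu_{0,R}(e^{sX})-\kappa\,\mu_{0,R}(U)+C_Rt\qquad(1\le s\le2).\tag{18}
$$

For a lower bound we switch on the sources first. Put $W(s)=\mu_+(e^{sX})$. The second inequality in (7) gives

$$
\mu_+\big(e^{s\sum\omega_xX_x}\big)\ge W(s)^{\sum\omega_x}.
$$

We treat the remaining factor $e^{-\kappa t\sum U_x}$ by Jensen's inequality, in the state that contains the sources only. In that state the expectation of $U_x$ is at most $\mu_{0,R}(U)$ if there is no source near $x$, and is bounded otherwise. Therefore

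$$
\Gamma(s)\ge\ln W(s)-\kappa\,\mu_{0,R}(U)-C_Rt\qquad(1\le s\le2).\tag{19}
$$

The constants in (18) and (19) do not depend on $Q$. Choose $t_n\to0$ and cubes $Q_n$ with $|\partial Q_n|/(t_n|Q_n|)\to0$, and call the resulting functions $\Gamma_n$. Letting first $n\to\infty$ and then $R\to\infty$, we obtain

$$
\lim_{n\to\infty}\Gamma_n(s)=\ln W(s)-\kappa\,\mu_+(U)\qquad(1\le s\le2).\tag{20}
$$

**Continuation to $s=0$.** By the Lee–Yang theorem, $Z_\omega(s,t)\ne0$ for $\mathrm{Re}\,s>0$. This property survives all the limits involved, including the removal of an auxiliary uniform source. The reason is Hurwitz's theorem: the limiting functions are positive for real $s$, so they do not vanish identically. Thus $\Gamma_n$ is analytic for $\mathrm{Re}\,s>0$.

We have $|Z_\omega(s,t)|\le Z_\omega(\mathrm{Re}\,s,t)$, and $Z_\omega$ increases with real $s\ge0$ by (7). Hence

$$
|e^{\Gamma_n(s)}|\le e^{\Gamma_n(2)}\qquad(0<\mathrm{Re}\,s<2),
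$$

and the right side is bounded, by (20). The function $W$ is entire. By Vitali's theorem, $e^{\Gamma_n(s)}$ converges to $W(s)e^{-\kappa\mu_+(U)}$ in the whole strip. So (20) holds for all $0<s\le2$. Since $\Gamma_n(0)\le\Gamma_n(s)$ and $W(s)\to1$ as $s\to0$,

$$
\limsup_{n\to\infty}\Gamma_n(0)\le-\kappa\,\mu_+(U).\tag{21}
$$

At $s=0$, however, we can compare with the free state. Let $E_\partial$ be the part of $E$ due to the bonds leaving $Q$. Let $U_Q$ be the part of $\sum_{x\in Q}U_x$ that involves only sites of $Q$. Removing the outgoing bonds lowers the partition function, by (7), and decouples $Q$ from its exterior. Hence

$$
Z_\omega(0,t)\ge\mu_+(e^{-E_\partial})\,\langle e^{-\kappa tU_Q}\rangle_Q\ge\exp\big(-C|\partial Q|-\kappa t|Q|\,\mu_f(U)\big).\tag{22}
$$

The last step uses Jensen's inequality and $\langle\cdot\rangle_Q\le\mu_f$ on $\mathcal K$.

It follows that $\liminf\Gamma_n(0)\ge-\kappa\mu_f(U)$. Together with (21), this gives $\mu_+(U)\le\mu_f(U)$. The opposite inequality holds by (7), so (12) is proved.

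### 2.4. Invariant Correlation Functions

For $b=\{x,y\}$ with $|x-y|\le1$, put $u_b(\tau)=\psi_x(\tau)\cdot\psi_y(\tau)$. Each term of $U$ contributes a non-negative amount to $\mu_+(U)-\mu_f(U)$. Thus (12) and translation invariance give $\mu_+(u_b(\tau))=\mu_f(u_b(\tau))$ for all $b$ and $\tau$.

Let $Y=\sum_b\int f_b\,u_b\,d\tau$ be a finite sum, with continuous functions $0\le f_b\le\min(J,1)$. For $0\le r\le1$ consider

$$
\Delta(r)=(\mu_+\otimes\mu_f)\big[(Y-Y')\,e^{-r(Y+Y')}\big].
$$

The exponential lowers the couplings of both systems by the same amount and leaves $J$ non-negative. Therefore (6) gives $\Delta(r)\ge0$ and $\Delta'(r)\le0$. Since $\Delta(0)=0$, the function $\Delta$ vanishes identically.

This means that $\ln\mu_+(e^{-rY})$ and $\ln\mu_f(e^{-rY})$ have the same derivative, so they are equal. The Laplace transforms of any finite family of smeared $u_b$ thus agree on an open set, and their joint distributions agree. The paths are continuous, so the same holds for the unsmeared variables $u_b(0)$.

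These variables determine the fields $\psi_x(0)$ in a cube up to a global $O(N)$ transformation, except on a set of Lebesgue measure zero. For $N=1$ this is clear, because they give the moduli and the relative signs of neighbours.

For $N=2$ they give the moduli, and they give the phase difference $\alpha_b$ across each bond up to a sign. Around a plaquette the four oriented $\alpha_b$ sum to zero modulo $2\pi$. Suppose that reversing some but not all of the four signs preserved this relation. Then a proper partial sum would be a multiple of $\pi$, which happens only on a null set. Any two bonds of the cube are connected by a chain of plaquettes that share bonds. The only remaining freedom is therefore a global reflection and a global rotation.

By (10), these null sets have probability zero in both states. We conclude that

$$
\mu_+(F)=\mu_f(F)\tag{23}
$$

for every $O(N)$-invariant polynomial $F$ in the fields at one time.

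### 2.5. The Order of the Transition

Let $F\in\mathcal K$ be such a polynomial. Let $\gamma_n\to\gamma_0$ be uniform couplings, with $h_n\ge0$. Let $\mu_n$ be either the free state at $\gamma_n$ or any limit, along a subsequence of $\mathcal L$, of the periodic states at $\gamma_n$.

By (7), $\mu_n(F)$ is bounded below by the expectation in a fixed cube $Q$ at $\gamma_n$. For large $n$ it is bounded above by the expectation with couplings $\gamma_n$ within distance $R$ of the origin and $\gamma_*$ outside. As $n\to\infty$, these bounds tend to $\langle F\rangle_Q$ and $\mu_{0,R}(F)$. Letting $Q$ and $R$ grow and using (23), we obtain

$$
\mu_n(F)\to\mu_f(F).\tag{24}
$$

In particular, $\mu_f(F)$ is a continuous function of $(J,a,g)$.

**The free energy.** By (10), changing the bonds on a surface changes the logarithm of the partition function by a surface term. We may therefore compute $p$ in free cubes. At $h=0$, its finite volume derivatives with respect to $J$, $a$ and $g$ converge boundedly to

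$$
\sum_i\mu_f(\psi_0\cdot\psi_{e_i}),\qquad\mu_f(|\psi_0|^2),\qquad-\mu_f(|\psi_0|^4).
$$

These functions are continuous, so $p$ is continuously differentiable. By (5), this proves part 2 of the Theorem.

**The order parameter.** Choose $h>0$ at which the convex function $p$ is differentiable, and put $\sigma=\partial_hp$. By $O(N)$ symmetry, $p$ is then also differentiable with respect to an $N$-component source. By convexity, the space-time average of $\psi$ on the periodic lattice converges to $\sigma$ in mean square.

Let $\psi_Q=|Q|^{-1}\sum_{x\in Q}\psi_x(0)$. We separate its zero mode and apply (8) to all the other modes. In any limit of periodic states this gives $\sigma^2\le\langle|\psi_Q|^2\rangle\le\sigma^2+\epsilon_Q$, where

$$
\epsilon_Q=N\sum_n\int_{[-\pi,\pi]^3}\frac{d^3k}{(2\pi)^3}\,\frac{\big||Q|^{-1}\sum_{x\in Q}e^{ikx}\big|^2}{(2\pi n)^2+J\hat k^2}.
$$

Letting $h\to0^+$ and using (24), we find

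$$
\sigma_0^2\le\mu_f(|\psi_Q|^2)\le\sigma_0^2+\epsilon_Q .\tag{25}
$$

In three space dimensions $1/\hat k^2$ is integrable. By dominated convergence, $\epsilon_Q\to0$ as $Q$ grows, uniformly for $J$ bounded away from zero. Thus $\sigma_0^2$ is a locally uniform limit of continuous functions. This proves part 1.

**The curvature.** Let $\gamma_0$ be a boundary point of the broken phase. By part 1, $\phi_0=0$ there, so the minimum of $V_T$ is unique.

Consider the susceptibility $\chi=\sum_y\int c_{0y}(\tau)\,d\tau$ in the free state, and suppose that it is finite at $\gamma_0$. Since $c^Q\le c$, a large enough cube $Q$ centred at the origin satisfies

$$
J\sum_{\langle vw\rangle:\,v\in Q,\,w\notin Q}\int c^Q_{0v}(\tau)\,d\tau<1 .
$$

This is a finite volume condition, so it also holds near $\gamma_0$. Iterating (9) shows that $\sup_\tau c_{0y}(\tau)$ decays exponentially in $|y|$ throughout that neighbourhood. Then (25) gives $\sigma_0=0$ throughout the neighbourhood, which is impossible at a boundary point. Hence $\chi=\infty$ at $\gamma_0$.

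Moreover, $\chi$ is the supremum of the continuous functions $\chi_Q=\sum_{y\in Q}\int c^Q_{0y}\,d\tau$. It therefore tends to infinity as $\gamma_0$ is approached.

Finally, (7) gives $\partial_hp\ge\langle\mathrm{Re}\,\psi_0\rangle_{Q,h}=\chi_Qh+o(h)$ for every $Q$. Taking the Legendre transform (2) and letting $Q$ grow yields $M_T^2\le T^2/\chi$. This proves part 3.

## 3. Analysis of the Results

We first relate the Theorem to the Hartree–Fock calculation. The Theorem applies at any transition point, and known estimates show that such points exist. The symmetry is restored at sufficiently high temperature [17]. It is broken at low temperature for sufficiently negative $m^2$, by the following argument of the type given in [18].

The path integral of (1) is invariant under a constant shift of the integration variable. Differentiating twice with respect to the shift shows that the second derivative of the action has non-negative mean:

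$$
Nm^2+\frac{N+2}{6}\,\lambda\,\langle|\Phi|^2\rangle\ge0 .
$$

Equation (25) for a single site gives $\langle|\Phi|^2\rangle\le\phi_0^2+NP_T(0)$, where $P_T(M)$ is the lattice version of the tadpole sum-integral in the gap equation of [2]. Hence

$$
\phi_0^2\ge-\frac{6N}{(N+2)\lambda}\Big[m^2+\frac{N+2}{6}\,\lambda\,P_T(0)\Big].\tag{26}
$$

For $N=1$, the bracket vanishes at the temperature $T_0$ where the Hartree–Fock mass at $\phi=0$ vanishes. In terms of the renormalized parameters of [2], and far below the cut-off, $T_0^2\simeq24m_R^2/\lambda_R$.

The exact theory is thus in the broken phase for all $T<T_0$, and its order parameter goes continuously to zero at some $T_c\ge T_0$. A second minimum $\phi_b\neq0$ at $T_c$ would appear in the exact potential as a flat segment $|\phi|\le\phi_b$. Part 3 excludes such a segment, however short. Of the two alternatives left open in [2], the very weakly first order transition does not occur, at either weak or strong coupling.

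The proof also applies to the classical XY model on $\mathbb Z^d$, with $\psi_x=e^{i\theta_x}$ and no variable $\tau$. Ginibre's inequality, the Lee–Yang theorem and the infrared bound all hold for this model [12–14]. The densities $\rho_B$ are bounded because the spins are. We take

$$
U_x=\sum_{i=1}^d\cos(\theta_x-\theta_{x+e_i}),\qquad X_x=\sum_{|y-x|\le1}\cos\theta_y,
$$

and let $\gamma_*$ have coupling $J+1$ and source $2(2d+1)$. Now $X^2-U\in\mathcal K$, so (14) follows directly from (7), without the Schwinger–Dyson equation. The steps from (15) to (25) are unchanged.

Hence the free energy of the XY model is continuously differentiable at all temperatures for $d\ge2$. For $d\ge3$ its spontaneous magnetization is continuous, and in particular vanishes at the critical point. This answers the continuity question listed in [10].

The results have three limitations. The cut-off is arbitrary but finite, as in [2], and we make no statement about its removal. The argument does not determine the critical exponents. It also does not cover $N\ge3$: the Lee–Yang theorem has recently been extended to the $O(N)$ model [19], but we do not know the analogue of (6) in that case.
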